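\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,algoruled,noend]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}

\title{Approximability of Vector Bin Covering in Fixed Dimension:\\
A Tight Threshold and a Better Ratio in 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In $d$-dimensional Vector Bin Covering, a set of vectors from $[0,1]^d$ is to be
split into as many parts as possible, each of which sums to at least $1$ in every
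coordinate. For $d\ge2$, the best known approximation ratio is the larger of $1/d$
and $\Omega(1/\log d)$ [Alon et al.\ '98].

We show that the ratio need not decay with the dimension. Let
$\beta^*=0.76803\ldots$ be the positive solution of $2\beta+e^{-\beta}=2$. For
every fixed $d$ and $\eps>0$ we give a deterministic polynomial-time algorithm
with asymptotic ratio $\beta^*-\eps$. We also prove that ratio $\beta^*+\eps$ is
NP-hard for every sufficiently large fixed $d$. Thus $\beta^*$ is exactly the best
asymptotic ratio that can be guaranteed in all fixed dimensions, unless
$\mathsf P=\mathsf{NP}$.

For $d=2$ we go further and raise the ratio from $1/2$ to $5/6-\eps$. Our
algorithms adapt to covering the technique of generating slack, which Bringmann,
Kulik, and W\k{e}grzycki recently developed for Vector Knapsack.
\end{abstract}

\section{Introduction}

This paper is about $d$-dimensional Vector Bin Covering, or \emph{$d$-Covering}.
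An instance is a set $I$ of items, where item $i$ has a weight vector
$w(i)\in[0,1]^d$. A set $C\subseteq I$ is a \emph{cover} if
$w_t(C):=\sum_{i\in C}w_t(i)\ge1$ in every dimension $t$. The task is to find the
largest number $\OPT$ of pairwise disjoint covers. This models dividing a stock
into as many viable units as possible, when a unit needs a minimum amount of each
of $d$ resources. See~\cite{CKPT17} for a survey.

The case $d=1$ is classical Bin Covering~\cite{AJKL84}. Already there, deciding
whether $\OPT\ge2$ contains the Partition problem, so one studies asymptotic
guarantees. An algorithm has \emph{asymptotic ratio} $\alpha$ if it always finds
at least $\alpha\cdot\OPT-O(1)$ disjoint covers. We treat $d$ as a constant.

\paragraph{Approximation Algorithms}
For $d=1$, Csirik, Johnson, and Kenyon~\cite{CJK01} achieved asymptotic ratio
$1-\eps$ for every $\eps>0$, and Jansen and Solis-Oba~\cite{JS03} made the running
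time polynomial in $1/\eps$. For $d\ge2$, Alon, Azar, Csirik, Epstein,
Sevastianov, Vestjens, and Woeginger~\cite{Alon98} gave algorithms with ratios
$1/d$ and $\Omega(1/\log d)$. To our knowledge these bounds have not been improved
since 1998, not even the ratio $1/2$ for $d=2$.

\paragraph{Lower Bounds}
Sandeep~\cite{San21} proved that a loss of $\Omega(\log d/\log\log d)$ is
unavoidable when $d$ is part of the input, unless $\mathsf P=\mathsf{NP}$. For
fixed $d\ge2$, Ray~\cite{Ray24} showed that beating the asymptotic ratio $997/998$
is NP-hard, and pointed to the large gap that remains for $d=2$. So in fixed
dimension the best ratio was only known to lie between $\Omega(1/\log d)$ and
$997/998$.

\subsection{Our Results}

We close this gap as $d$ grows, and narrow it for $d=2$. Throughout,
$\beta^*=0.76803\ldots$ denotes the positive solution of
\[ 2\beta+e^{-\beta}=2 . \]

\paragraph{A Ratio Independent of the Dimension}
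Our main algorithm improves the known ratio for every $d\ge 2$.

\begin{theorem}\label{thm:main}
For all fixed $d\ge2$ and $\eps>0$, $d$-Covering has a deterministic
polynomial-time algorithm with asymptotic ratio $\beta^*-\eps$.
\end{theorem}

The degree of the polynomial and the additive constant depend on $d$ and $\eps$.
This is why Theorem~\ref{thm:main} is consistent with~\cite{San21}.

\paragraph{A Matching Lower Bound}
The constant $\beta^*$ cannot be improved.

\begin{theorem}\label{thm:hard}
For every $\eps>0$ there is a $d_0$ such that for each fixed $d\ge d_0$ the
following is NP-hard: given a $d$-Covering instance and a number $m$, distinguish
$\OPT\ge m$ from $\OPT\le(\beta^*+\eps)m$. This remains true if $m$ is required to
exceed any given constant.
\end{theorem}

\begin{corollary}
Let $\alpha_d$ be the supremum of the asymptotic ratios of polynomial-time
algorithms for $d$-Covering. If $\mathsf P\ne\mathsf{NP}$, then
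$\lim_{d\to\infty}\alpha_d=\beta^*$.
\end{corollary}

\paragraph{A Better Ratio for 2-Covering}
In two dimensions one can do strictly better than $\beta^*$.

\begin{theorem}\label{thm:two}
For every fixed $\eps>0$, $2$-Covering has a deterministic polynomial-time
algorithm with asymptotic ratio $5/6-\eps$.
\end{theorem}

We do not determine $\alpha_d$ for any individual $d\ge2$. In particular, we do
not know whether $5/6$ is optimal for $d=2$.

\subsection{Technical Overview}

\paragraph{Generating Slack}
Our starting point is the approximation scheme for Vector Knapsack of Bringmann,
Kulik, and W\k{e}grzycki~\cite{BKW26}. Rounding weights is safe only for solutions
that have slack. They show that slack can be bought for a few items, with a basic
solution of an LP bounding how many. They then keep the leading items of a
solution exact and exchange all the others for one of few representatives. They
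also observe that slack is needed in just $d-1$ dimensions, since the last one can
be treated exactly.

Their lemma removes items from a single knapsack, so it does not apply to covering
as stated. A cover gains slack only by receiving items, and these must come from
other covers. We carry their idea over by giving up some covers and spending their
items on slack for the rest.

\paragraph{Stage 1: Few Items per Cover}
We first give up an $\eps$-fraction of the covers. This frees enough slack to
round the total weight of the insignificant items in each remaining cover to one
of constantly many representative vectors. An LP then assembles bundles with these
weights, and further freed items pay for the fractional entries of a basic
solution. The resulting instance has only $O(\OPT)$ items
(Section~\ref{sec:sparse}). This alone gives ratio $1/2-\eps$ in every fixed
dimension.

\paragraph{Stage 2: Two Items for One}
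Next we solve the configuration LP and draw about $\beta\cdot\OPT$ covers from its
solution at random. Some items are drawn repeatedly. We pay for each repetition
with two undrawn items whose sum dominates the repeated item. Such pairs exist by
the Erd\H{o}s--Szekeres theorem: almost all items lie on long chains that are
monotone in every coordinate, and on such a chain an item is dominated by any
predecessor together with any successor. An item is undrawn with probability about
$e^{-\beta}$, and it has about $\beta-1+e^{-\beta}$ repetitions in expectation.
The supply meets twice the demand exactly when $\beta\le\beta^*$
(Section~\ref{sec:main}).

\paragraph{Slack in One Dimension}
For $d=2$ we use slack in the first dimension only. Order a cover by first weight
and keep its first $j$ items exact. One extra item as heavy as item $j+1$ then
pays for rounding the first weights of \emph{all} later items, and their second
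weights are handled without loss. The choices $j=0,\dots,4$ ask for five different
extra items, so giving up one cover pays for five others. It remains to choose the
exact parts disjointly, which turns out to be possible because $j(5-j)\le6$
(Section~\ref{sec:two}).

\paragraph{Why $\beta^*$ Is Optimal}
The lower bound forces every algorithm to make the same trade as Stage~2. Items
are vertices of a $k$-partite hypergraph. A cover needs an item from each class,
and the items that are alone in their class must essentially lie in one hyperedge.
Every other class costs two items. In a hard instance of maximum coverage, no
choice of hyperedges covers noticeably more vertices than a random choice, which
gives the same equation for $\beta$ (Section~\ref{sec:hard}).

\subsection{Further Related Work}

Vector Bin \emph{Packing} behaves differently. In fixed dimension it has
asymptotic ratio $1+\ln d+\eps$~\cite{BCS09}, and $\Omega(\log d)$ is
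necessary~\cite{San21}. Slack in all dimensions but one was used for that problem
by Bansal, Eli\'a\v{s}, and Khan~\cite{BEK16}, and by Kulik, Mnich, and
Shachnai~\cite{KMS23} in their ratio $4/3+\eps$ for $d=2$.

Several of our steps rest on other known ideas. Classifying items by rank, and
fixing a deficit with items of higher rank, goes back to~\cite{CJK01}. The count
of fractional entries in an assignment LP is as in~\cite{LST90}. Sampling from a
configuration LP and then repairing is in the spirit of~\cite{BCS09}. In
Section~\ref{sec:two} we use linear grouping~\cite{FL81}, and a way of selecting
sets with prescribed probabilities that is familiar from iterated
packing~\cite{PP14} and contention resolution~\cite{EFGT20}. The lower bound uses
a partite version of Feige's construction for maximum coverage~\cite{Fei98},
copies of hyperedges in the spirit of~\cite{GL17}, and two dimensions to test an
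equality as in~\cite{KS10}. Sandeep~\cite{San21} earlier embedded bounded-degree
set systems into constant dimension for packing.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$ and $a^+=\max\{a,0\}$, and compare vectors
coordinatewise. Weights are rational. Following~\cite{BKW26}, a \emph{virtual
item} is a set of items that is treated as a single item, with the sum of their
weights. Its weights may exceed $1$. Disjoint covers made of pairwise disjoint
virtual items yield disjoint covers of the original instance.

In Sections~\ref{sec:sparse}--\ref{sec:two} we fix $d$ and a rational
$\eps\in(0,1/10)$, and $O(\cdot)$ hides factors that depend only on these. It
suffices to prove the ratios $\beta^*-c\eps$ and $5/6-c\eps$ for an absolute
constant $c$. We assume $\OPT\ge1$ and set
\[ L=\lceil 4d^3/\eps\rceil,\qquad K=dL+1,\qquad k=\lceil K/\eps\rceil . \]

We use two classical facts. By the Erd\H{o}s--Szekeres theorem~\cite{ES35}, every
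sequence of $h^2$ reals has a weakly monotone subsequence of length $h$. By the
Efron--Stein inequality~\cite{Ste86}, if $Y$ is a function of independent random
variables and $Y^{(j)}$ is its value after resampling the $j$-th variable, then
$\Var Y\le\frac12\sum_j\E(Y-Y^{(j)})^2$.

\section{A Simple Improved Algorithm for $d$-Covering}\label{sec:sparse}

Section~\ref{sec:sparselemma} reduces the number of items to $O(\OPT)$. All our
algorithms begin with this step. Section~\ref{sec:simple} derives ratio $1/2-\eps$
from it as a warmup.

\subsection{Sparsification Lemma}\label{sec:sparselemma}

\begin{lemma}[Sparsification Lemma]\label{lem:sparse}
Given $I$, we can compute in polynomial time a list of pairs $(J,m)$, where $J$ is
a set of at most $Km$ pairwise disjoint virtual items. At least one pair is
\emph{good}, meaning that $m=\OPT(I)$ and $\OPT(J)\ge(1-\eps)m-2d$.
\end{lemma}

\begin{proof}
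We try every $m\in[|I|]$, and analyze $m=\OPT(I)$. If $|I|\le Km$ we take $J=I$.
Otherwise, let $T_t$ consist of the $Lm$ heaviest items in dimension $t$, and let
$\tau_t=\min_{i\in T_t}w_t(i)$. Put $T=\bigcup_tT_t$ and $F=I\setminus T$. Every
$i\in F$ has $w_t(i)\le\tau_t$ for all $t$.

\medskip\noindent\emph{Generating slack.}
Fix a partition of $I$ into $m$ covers. Let $\gamma=\eps/(2d)$ and
$s=\lceil\gamma m\rceil$. For each $t\in[d]$, mark
\begin{enumerate}
\item[(a)] the $s$ covers that contain the most items of $T_t$, and
\item[(b)] the $s$ covers $C$ with the largest $w_t(C\cap F)$.
\end{enumerate}
Let $\mu_t$ be the smallest value of $w_t(C\cap F)$ among the covers in (b). The
number $m'$ of unmarked covers is at least $m-2ds\ge(1-\eps)m-2d$. If $m'=0$ then
$J=\emptyset$ is good, so we add this pair to the list and assume $m'\ge1$.

By (a), for each $t$ the marked covers contain at least $sL\ge2d^2m$ items of
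$T_t$. We call the items of $T$ in marked covers \emph{spare}. By (b), each
unmarked cover has $w_t(C\cap F)\le\mu_t$, and the items of $F$ in marked covers
have total weight at least $\gamma m\mu_t$ in dimension $t$. Split each of the
latter items evenly among the unmarked covers. This gives a fractional assignment
of $F$ in which each unmarked cover $C$ receives weight at least
\begin{equation}\label{eq:slack}
w_t(C\cap F)+\gamma\mu_t\qquad\text{in each dimension }t .
\end{equation}

\noindent\emph{Representatives.}
If $\mu_t>0$, pick $g_t\in(\gamma\mu_t/2,\gamma\mu_t]$ of the form
$\gamma2^jw_t(i)$, with $i\in I$ and an integer $0\le j\le\log_2|I|$. This is
possible since $\mu_t$ is a sum of at most $|I|$ weights. If $\mu_t=0$, put
$g_t=0$. For an unmarked cover $C$, obtain $f_t(C)$ by rounding $w_t(C\cap F)$ up
to a multiple of $g_t$. Then $f_t(C)$ is at most the value in~\eqref{eq:slack},
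and it belongs to $g_t\cdot\{0,\dots,\lceil2/\gamma\rceil\}$.

There are polynomially many choices for $g_1,\dots,g_d$, and for each of them
there are $O(1)$ possible vectors $f(C)$. So we can enumerate polynomially many
multisets of at most $m$ vectors, one of which is the multiset
$\{f^1,\dots,f^{m'}\}$ of the vectors $f(C)$.

\medskip\noindent\emph{Bundling.}
For each enumerated multiset, we compute a vertex $z$ of the following polytope,
if it is nonempty:
\[
z\ge0,\qquad \sum_{b\in[m']}z_{ib}=1\quad(i\in F),\qquad
\sum_{i\in F}w_t(i)z_{ib}\ge f^b_t\quad(b\in[m'],\ t\in[d]).
\]
Let $R_b=\{i:z_{ib}=1\}$. We output the set $J$ that consists of the items of $T$
and the virtual items $R_b$. Its size is at most $dLm+m=Km$.

For the correct multiset the polytope is nonempty by~\eqref{eq:slack}. Its vertex
$z$ has at most $|F|+dm'$ nonzero entries. If $u$ entries are fractional, then at
most $u/2$ items are split, so $z$ has at least $|F|+u/2$ nonzero entries. Hence
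$u\le2dm$. If $u_b$ of the fractional entries belong to $b$, then
$w_t(R_b)\ge f^b_t-u_b\tau_t$.

For the unmarked cover $C$ that corresponds to $b$, take the items of $C\cap T$,
the virtual item $R_b$, and $u_b$ spare items of $T_t$ for each $t$. In total this
needs $du\le2d^2m$ spare items, so distinct ones can be chosen greedily. The
weight of the resulting set in dimension $t$ is at least
$w_t(C\cap T)+f_t(C)\ge w_t(C)\ge1$. Thus $\OPT(J)\ge m'$.
\end{proof}

Our algorithms run on every pair in the list and return the best result. Their
output is always feasible, so we only analyze a good pair $(J,m)$. We write
$n=|J|\le Km$. Among any disjoint covers, at most $n/k\le\eps m$ have more than
$k$ items. Therefore
\begin{equation}\label{eq:short}
J\text{ has at least }(1-2\eps)m-2d\text{ disjoint covers with at most $k$ items each.}
\end{equation}
Let $\mathcal C$ be the family of all covers in $J$ with at most $k$ items. The
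\emph{configuration LP}
\begin{equation}\label{eq:lp}
\max\Big\{\sum_{C\in\mathcal C}x_C\ :\ x\ge0,\ \
\sum_{C\ni i}x_C\le1\text{ for all }i\in J\Big\}
\end{equation}
has polynomial size, and by~\eqref{eq:short} its value is at least
$(1-2\eps)m-2d$.

\subsection{A Simple Algorithm}\label{sec:simple}

Truncate all weights in $J$ at $1$, and round them down to multiples of $1/(2k)$.
Only $O(1)$ distinct vectors remain, so dynamic programming over their
multiplicities solves the rounded instance in polynomial time. Now merge the
covers in~\eqref{eq:short} in pairs. Each union has at most $2k$ items and
truncated weight at least $2$ in every dimension, so it is still a cover after
rounding. Hence we find at least $(1/2-\eps)m-O(1)$ covers.

\section{Further Improved Algorithm for $d$-Covering}\label{sec:main}

The simple algorithm pays twice for every item. We now pay twice only for the
repetitions in a random sample of covers, and prove Theorem~\ref{thm:main}. Fix a
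rational $\beta\in[\beta^*-\eps,\beta^*]$, and set
\[ b=\lceil k(5K/\eps)^2\rceil,\qquad q=\lceil2K/\eps\rceil . \]

\subsection{Monotone Chains}

A \emph{chain} is a sequence of distinct items along which each of the $d$ weights
is weakly increasing or weakly decreasing. The direction may depend on the
dimension.

\begin{lemma}[Two for One]\label{lem:chains}
In polynomial time we can partition all but $O(1)$ items of $J$ into chains of
length $qb$. If $i^-,i,i^+$ appear on a chain in this order, then
$w(i^-)+w(i^+)\ge w(i)$.
\end{lemma}

\begin{proof}
List any $(qb)^{2^d}$ items in an arbitrary order, and apply the
Erd\H{o}s--Szekeres theorem once per dimension. This leaves a chain of length
$qb$, which we can find by exhaustive search. Remove it and repeat while enough
items remain. By monotonicity, $w_t(i)\le\max\{w_t(i^-),w_t(i^+)\}$ for every $t$.
\end{proof}

We cut each chain into $q$ \emph{blocks} of $b$ consecutive items. A block is
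\emph{inner} if it is neither first nor last on its chain. The two blocks next to
an inner block are its \emph{neighbors}.

\subsection{Repairing a Sample}

Consider a list $C_1,\dots,C_N$ of covers from $\mathcal C$, and let $N_i$ be the
number of them that contain item $i$. Every occurrence of an item after its first
is a \emph{repetition}. The \emph{supply} and \emph{demand} of a block $B$ are
\[ S_B=|\{i\in B:N_i=0\}|,\qquad D_B=\sum_{i\in B}(N_i-1)^+ . \]
We define the \emph{defect} of the list as
\[
Y=\sum_{B\text{ inner}}\ \sum_{B'\text{ neighbor of }B}
\big(D_B-\lfloor S_{B'}/2\rfloor\big)^+
\ +\sum_{i\text{ in no inner block}}(N_i-1)^+ .
\]

\begin{lemma}\label{lem:repair}
From the list we can compute at least $N-Y$ disjoint covers in polynomial time.
\end{lemma}

\begin{proof}
Each block $B'$ sets aside $\lfloor S_{B'}/2\rfloor$ of its unused items for the
preceding block, and as many others for the following block. In an inner block,
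replace as many repetitions as possible by two items set aside for this block, one
from each neighbor. By Lemma~\ref{lem:chains}, a cover remains a cover under such
a replacement. At most $Y$ repetitions are left. After discarding the covers that
contain them, the remaining covers are disjoint.
\end{proof}

\begin{lemma}\label{lem:defect}
Let $x$ be a solution of~\eqref{eq:lp} with value $X$, and suppose that
$N=\lfloor\beta X\rfloor\ge b$. Draw $C_1,\dots,C_N$ independently, with
$\Pr[C_j=C]=x_C/X$. Then $\E Y\le2\eps m+O(1)$.
\end{lemma}

\begin{proof}
A draw contains item $i$ with some probability $p_i\le1/X\le\beta/N$. From
$e^{\beta/N}\ge1+\beta/N$ and Bernoulli's inequality we get
\[
\Pr[N_i=0]\ge(1-\beta/N)^N\ge e^{-\beta}(1-\beta^2/N^2)^N\ge e^{-\beta}-1/N .
\]
The function $\lambda-1+e^{-\lambda}$ is increasing for $\lambda\ge0$, so
\[
\E(N_i-1)^+=Np_i-1+(1-p_i)^N\le\beta-1+e^{-\beta}\le e^{-\beta}/2 .
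\]
The last step is the inequality $2\beta+e^{-\beta}\le2$, which holds because
$0\le\beta\le\beta^*$. Consequently, any two blocks $B,B'$ satisfy
\begin{equation}\label{eq:mean}
\E D_B-\tfrac12\E S_{B'}\le\frac b{2N}\le\frac12 .
\end{equation}

Next we bound the variances. Replacing one draw $C$ by $C'$ changes each of $S_B$
and $D_B$ by at most $\max\{|C\cap B|,|C'\cap B|\}$. Covers in $\mathcal C$ have
at most $k$ items, so the Efron--Stein inequality gives
\[
\Var S_B,\ \Var D_B\ \le\ N\cdot\E|C_1\cap B|^2\ \le\ kN\sum_{i\in B}p_i\ \le\ kb .
\]
By~\eqref{eq:mean},
\[
\big(D_B-\lfloor S_{B'}/2\rfloor\big)^+
\le|D_B-\E D_B|+\tfrac12|S_{B'}-\E S_{B'}|+1 ,
\]
and the right side has expectation at most $\frac32\sqrt{kb}+1$. Each of the at
most $n/b$ inner blocks therefore contributes at most $5\sqrt{kb}$ to $\E Y$. At
most $2n/q+O(1)$ items lie in no inner block, and each contributes at most $1$.
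Since $n\le Km$, the choice of $b$ and $q$ yields
\[ \E Y\le5n\sqrt{k/b}+2n/q+O(1)\le2\eps m+O(1).\qedhere \]
\end{proof}

\subsection{The Algorithm}

Algorithm~\ref{alg:main} combines these steps and removes the randomness.

\begin{algorithm}[ht]
\caption{Covering a sparse instance $(J,m)$}\label{alg:main}
Compute an optimal solution $x$ of~\eqref{eq:lp}. Let $X$ be its value and
$N=\lfloor\beta X\rfloor$.\;
If $N<b$, return no covers.\;
Form chains and blocks by Lemma~\ref{lem:chains}.\;
\For{$j=1,\dots,N$}{
Choose $C_j$ in the support of $x$ to minimize $\E[Y\mid C_1,\dots,C_j]$, where
the later covers are drawn as in Lemma~\ref{lem:defect}.\;
}
Return the covers obtained from $C_1,\dots,C_N$ by Lemma~\ref{lem:repair}.\;
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each term of $Y$ depends on the counts $N_i$ of at most $2b$ items. The joint
conditional distribution of these counts can be computed by dynamic programming
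over the draws, with at most $(N+1)^{2b}$ states per draw. So
Algorithm~\ref{alg:main} runs in polynomial time.

Consider a good pair $(J,m)$. If $N<b$ then $m=O(1)$, and there is nothing to
prove. Otherwise the conditional expectation never increases during the loop, so
the final list has defect at most $2\eps m+O(1)$ by Lemma~\ref{lem:defect}. By
Lemma~\ref{lem:repair}, the number of covers returned is at least
\[
\beta X-2\eps m-O(1)\ge(\beta^*-\eps)(1-2\eps)m-2\eps m-O(1)
\ge(\beta^*-5\eps)m-O(1).\qedhere
\]
\end{proof}

\section{A $(5/6-\eps)$-Approximation for 2-Covering}\label{sec:two}

In this section $d=2$, and we prove Theorem~\ref{thm:two}. Let $x$ be a basic
optimal solution of~\eqref{eq:lp}, so its support has at most $n$ covers. Put
$\Delta=\lceil kK/\eps\rceil$. At most $kn/\Delta\le\eps m$ items lie in more than
$\Delta$ covers of the support. We set $x_C=0$ for each cover that contains such
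an item. Now every item lies in at most $\Delta$ covers of the support, and the
value of $x$ is $X\ge(1-3\eps)m-O(1)$.

\subsection{Plans and Their Completion}

Order $J$ by non-increasing first weight, with ties broken in a fixed way. A
\emph{plan} is a pair $(C,j)$ with $x_C>0$ and $j\in\{0,1,2,3,4\}$. Its
\emph{core} consists of the first $\min\{j,|C|\}$ items of $C$, and the other
items of $C$ form its \emph{tail}. If the tail is nonempty, its first item is the
\emph{lead}. A plan makes one \emph{request} for each item of $C$, and a second
request for its lead. The five plans of a cover have different leads, so
\begin{equation}\label{eq:six}
\text{the plans of $C$ make at most six requests in total for any item of $C$.}
\end{equation}

We partition the items in three steps. Let $s_1=\lceil\eps m\rceil$ and
$s_2=\lceil\eps m/k^2\rceil$.
\begin{enumerate}
\item Cut the ordered set $J$ into \emph{groups} of $s_1$ consecutive items, of
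which the last may be smaller. There are at most $k$ groups. Let $\theta_a$ be the
largest first weight in group $a$.
\item Split group $a$ into at most $k$ \emph{classes}, such that first weights
within a class differ by at most $\theta_a/k$.
\item Sort each class by non-increasing second weight, and cut it into
\emph{cells} of $s_2$ consecutive items, of which the last may be smaller.
\end{enumerate}
There are at most $k^2$ classes and at most $n/s_2+k^2=O(1)$ cells. For a set
$\cP$ of plans and a cell $Z$, let $r_\cP(Z)$ be the number of requests that the
plans in $\cP$ make for items of $Z$.

\begin{lemma}[Completion with Slack in One Dimension]\label{lem:complete}
Let $\cP$ be a set of plans with pairwise disjoint cores, such that
$r_\cP(Z)\le|Z|$ for every cell $Z$. Then we can compute at least
$|\cP|-s_1-k^2s_2$ disjoint covers in polynomial time.
\end{lemma}

\begin{proof}
Every plan keeps its core. It has one \emph{tail request} for each tail item, and
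we call the second request for its lead the \emph{lead request}. Since
$r_\cP(Z)\le|Z|$, we can allot distinct items outside all cores to the tail and
lead requests, each from the cell of the requested item.

We now shift the allotted items. In each class, list the tail requests in the
order of their cells. Give the $u$-th request the item that was allotted to
request $u-s_2$. A cell has at most $s_2$ requests, so this item comes from an
earlier cell of the same class. Similarly, list all lead requests in the order of
their groups, and give the $u$-th the item that was allotted to request $u-s_1$.
This item comes from an earlier group. At most $s_1+k^2s_2$ requests receive
nothing, and we discard their plans.

Consider a remaining plan $(C,j)$, and the set formed by its core and the items it
received. If its tail is empty, this set is $C$. Otherwise, each tail item has
been replaced by an item of at least the same second weight, so dimension $2$ is
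covered. Suppose that the lead is in group $a$. Then all tail items are in group
$a$ or later, so each of the at most $k$ replacements loses at most $\theta_a/k$
in dimension $1$. The item given to the lead request has first weight at least
$\theta_a$, which makes up for this loss.
\end{proof}

\subsection{Selecting Disjoint Cores}

\begin{lemma}\label{lem:select}
In polynomial time we can compute a set $\cP$ of plans with pairwise disjoint
cores, such that $|\cP|\ge\frac56X-O(\sqrt n)$ and $r_\cP(Z)\le|Z|+O(\sqrt n)$ for
every cell $Z$.
\end{lemma}

\begin{proof}
We first describe a random process that selects each plan $P=(C,j)$ with
probability exactly $p_P:=x_C/6$. Call two plans adjacent if their covers
intersect. This graph has degree at most $5k\Delta$, so we can color it properly
with $O(1)$ colors. Process the plans in $O(1)$ rounds, one for each combination
of $j$ and a color, in order of \emph{decreasing} $j$. A plan is \emph{free} if
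its core is disjoint from the cores selected in earlier rounds. Each plan $P$ has
an independent coin that shows heads with probability $p_P/\Pr[P\text{ is free}]$.
We select $P$ if it is free and its coin shows heads. Plans in the same round are
not adjacent, so the selected cores are always disjoint.

We show by induction on the rounds that $\Pr[P\text{ is free}]\ge p_P$. Then the
coin is well defined and $P$ is selected with probability $p_P$. For $j=0$ the
plan is always free. Let $j\ge1$, and let $i$ be in the core of $P$. The plans
$(C',j')$ with $i\in C'$ and $j'\ge j$ have total $p$-value at most $(5-j)/6$.
They include $P$, as well as every earlier plan whose core contains $i$. So $i$ is
taken before the round of $P$ with probability at most $(5-j)/6-p_P$. Since
$j(5-j)\le6$, a union bound over the core gives
\[
\Pr[P\text{ is not free}]\le j\Big(\frac{5-j}6-p_P\Big)\le1-p_P .
\]

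The selected set $\cP$ thus has $\E|\cP|=\frac56X$. By~\eqref{eq:six} and the
constraints of~\eqref{eq:lp}, it also has $\E\,r_\cP(Z)\le|Z|$ for every cell $Z$.

The degree and the number of rounds are constant. Hence the indicator of $P\in\cP$
depends only on $O(1)$ coins near $P$, and it is independent of all but $O(1)$
other indicators. This also lets us compute all biases exactly, each with $O(1)$
arithmetic operations on entries of $x$. The quantities $|\cP|$ and $r_\cP(Z)$ are
linear combinations of at most $5n$ indicators with coefficients $O(1)$, so they
have variance $O(n)$. Therefore
\[
V=\big(|\cP|-\E|\cP|\big)^2+\sum_Z\big(r_\cP(Z)-\E\,r_\cP(Z)\big)^2
\]
has expectation $O(n)$. Each term in the expansion of $V$ depends on $O(1)$ coins,
so we can compute the conditional expectations of $V$. Fixing the coins one at a
time gives an outcome with $V=O(n)$, as required.
\end{proof}

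\begin{proof}[Proof of Theorem~\ref{thm:two}]
Compute $\cP$ by Lemma~\ref{lem:select}. While some cell has $r_\cP(Z)>|Z|$,
remove a plan that makes a request in $Z$. There are $O(1)$ cells, so this removes
$O(\sqrt n)$ plans. Then apply Lemma~\ref{lem:complete}. For a good pair $(J,m)$
the number of covers is at least
\[
\tfrac56(1-3\eps)m-2\eps m-O(\sqrt m)\ge\big(\tfrac56-6\eps\big)m-O(1).\qedhere
\]
\end{proof}

\section{A Matching Lower Bound}\label{sec:hard}

We now prove Theorem~\ref{thm:hard}. Section~\ref{sec:hyper} constructs a hard
hypergraph, and Section~\ref{sec:embed} encodes it in constantly many dimensions.
The notation in this section is independent of the previous ones.

A Label Cover instance consists of a bipartite graph with sides $A$ and $B$,
alphabets $\Sigma_A$ and $\Sigma_B$, and a map $\pi_{ab}:\Sigma_A\to\Sigma_B$ for
each edge $ab$. A labeling of the vertices satisfies $ab$ if $\pi_{ab}$ maps the
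label of $a$ to the label of $b$. We use the following consequence of the PCP
theorem and parallel repetition.

\begin{theorem}[\cite{ALMSS98,Raz98,Fei98}]\label{thm:lc}
For every $\delta>0$ there are alphabets $\Sigma_A,\Sigma_B$ and integers
$q_A,q_B$ for which the following is NP-hard. Given a Label Cover instance with
all degrees equal to $q_A$ in $A$ and to $q_B$ in $B$, distinguish the case that
some labeling satisfies all edges from the case that no labeling satisfies more
than a $\delta$-fraction of them.
\end{theorem}

We may assume that all degrees equal a constant $q$. Indeed, replace each vertex
of $A$ by $q_A$ copies, each vertex of $B$ by $q_B$ copies, and each edge by a
complete bipartite graph. This preserves the optimal fraction of satisfied edges,
as one sees by picking a random copy of each vertex. Now $|A|=|B|$, and by
K\H{o}nig's theorem we can color the edges properly with the colors $[q]$. We
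write $v^c$ for the neighbor of $v$ along the edge of color $c$. By taking
disjoint copies of the instance, we may also assume that $|A|$ exceeds any given
constant.

\subsection{A Hard Partite Hypergraph}\label{sec:hyper}

A hypergraph is \emph{$(k,m)$-partite} if its vertices are split into $k$ classes
of size $m$, and each hyperedge has exactly one vertex in each class. Two vertices
are \emph{adjacent} if some hyperedge contains both. A \emph{clique} is a set of
pairwise adjacent vertices.

\begin{lemma}\label{lem:hyper}
For every $\eps\in(0,1)$ there are constants $k,f\ge2$ for which the following is
NP-hard. We are given a $(k,m)$-partite hypergraph $H$ of maximum degree at most
$f$, in which each clique with more than $\eps k$ vertices lies inside a
hyperedge. The task is to distinguish between two cases:
\begin{itemize}
\item \textup{(Yes)} $H$ has $m$ disjoint hyperedges.
\item \textup{(No)} For every $\beta\in[0,1]$, any set of at most $\beta m$
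hyperedges covers at most a $(1-e^{-\beta}+\eps)$-fraction of the vertices.
\end{itemize}
This remains true if $m$ is required to exceed any given constant.
\end{lemma}

\begin{proof}
Let $r=\lceil3/\eps\rceil$ and $\ell=3r/\eps$. We reduce from Label Cover with
$\delta=\eps/(3r^2\ell^2)$, in two steps.

\medskip\noindent\emph{The hypergraph $H_0$.}
Its vertices are the triples $(b,c,x)$ with $b\in B$, $c\in[q]^{\Z_r}$, and
$x\in\Z_r^{\Sigma_B}$. For $a\in A$, $j\in\Z_r$, and $\alpha\in\Sigma_A$, it has
the hyperedge
\[
e(a,j,\alpha)=\{(b,c,x)\ :\ b=a^{c_j},\ \ x(\pi_{ab}(\alpha))=j\}.
\]
Hyperedges with different indices count as distinct. Two vertices are in the same
class if they have the same $c$ and their functions $x$ differ by a constant. For
a given hyperedge, $c$ determines $b$, and exactly one of the $r$ shifts of $x$
satisfies the second condition. So $H_0$ is $(k_0,m_0)$-partite with
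$k_0=q^rr^{|\Sigma_B|-1}$ and $m_0=r|A|$. Its degrees are at most
$f:=r|\Sigma_A|$.

\medskip\noindent\emph{The hypergraph $H$.}
Let $M=\lceil f^2/\eps\rceil$. For each vertex $u$ of $H_0$, give the hyperedges
$e\ni u$ distinct positions $\mathrm{pos}_u(e)\in[f]$. The vertices of $H$ are the
pairs $(u,y)$ with $y\in\Z_M^f$. For each hyperedge $e$ of $H_0$ and each
$z\in\Z_M$, it has the hyperedge
\[
(e,z)=\{(u,y)\ :\ u\in e,\ \ y_{\mathrm{pos}_u(e)}=z\}.
\]
Two vertices $(u,y)$ and $(u',y')$ are in the same class if $u$ and $u'$ are, and
$y-y'$ is constant. As before, $H$ is $(k,m)$-partite with $k=k_0M^{f-1}$ and
$m=m_0M$, and its degrees are at most $f$. Two distinct hyperedges share at most
$k_0M^{f-2}=k/M$ vertices.

\begin{claim}
Every clique $Z$ with $|Z|>\eps k$ lies inside a hyperedge.
\end{claim}
\begin{proof}
Note that $\eps k\ge1$. The at most $f$ hyperedges through any one vertex of $Z$
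cover $Z$, so some hyperedge $h$ has $|Z\cap h|\ge|Z|/f$. Suppose that there is a
vertex $v\in Z\setminus h$. The hyperedges through $v$ cover $Z\cap h$, and each
meets $h$ in at most $k/M$ vertices. Then $|Z|\le f^2k/M\le\eps k$, a
contradiction.
\end{proof}

\noindent\emph{Completeness.}
Let $\lambda$ be a labeling that satisfies all edges. Take the $m$ hyperedges
$(e(a,j,\lambda(a)),z)$ for all $a,j,z$. A vertex $(b,c,x)$ of $H_0$ lies in
$e(a,j,\lambda(a))$ for $j=x(\lambda(b))$ and $a=b^{c_j}$. So these $m$ hyperedges
cover all $km$ vertices of $H$, and hence they are disjoint.

\medskip\noindent\emph{Soundness.}
Suppose that no labeling satisfies more than a $\delta$-fraction of the edges. Let
$\cS$ be a set of at most $\beta m$ hyperedges of $H$, and let $\xi_e$ be the
fraction of $z\in\Z_M$ with $(e,z)\in\cS$. Form a random set $\cS_0$ of hyperedges
of $H_0$ by including each $e$ independently with probability $\xi_e$. Then
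$\E|\cS_0|\le\beta m_0$. For each $u$, the fraction of $y$ for which $\cS$ misses
$(u,y)$ is $\prod_{e\ni u}(1-\xi_e)$. This is also the probability that $\cS_0$
misses $u$. It therefore suffices to show that $\cS_0$ misses a uniformly random
vertex $(b,c,x)$ with probability at least $e^{-\beta}-\eps$.

Let $\Lambda(a,j)=\{\alpha:e(a,j,\alpha)\in\cS_0\}$, and define
\[
a_j=b^{c_j},\qquad P_j=\pi_{a_jb}\big(\Lambda(a_j,j)\big),\qquad
W=\sum_{j\in\Z_r}|\Lambda(a_j,j)| .
\]
Each $a_j$ is uniform in $A$, so $\E W\le\beta r$ and $\Pr[W>\ell]\le\eps/3$.

Fix $\cS_0$ and $j\ne j'$, and consider the following random labeling. Each
$a\in A$ takes a uniform label from $\Lambda(a,j)$. Each $b\in B$ picks a uniform
neighbor $a'$, and takes the image under $\pi_{a'b}$ of a uniform label from
$\Lambda(a',j')$. Where a list is empty, the label is arbitrary. The colors $c_j$
and $c_{j'}$ are independent and uniform. So the expected fraction of satisfied
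edges is at least $\Pr[W\le\ell\text{ and }P_j\cap P_{j'}\ne\emptyset]/\ell^2$,
and this is at most $\delta$. By a union bound, the sets $P_j$ are pairwise
disjoint except with probability $\eps/3+r^2\ell^2\delta=2\eps/3$.

The vertex $(b,c,x)$ is missed if and only if $x(\sigma)\ne j$ for all $j$ and all
$\sigma\in P_j$. When the sets $P_j$ are disjoint, this has probability at least
$(1-1/r)^W$ over the choice of $x$. By Jensen's inequality and
$(1-1/r)^{r-1}\ge1/e$, the overall probability is at least
\[
(1-1/r)^{\beta r}-\frac{2\eps}3\ \ge\ e^{-\beta}-\frac1r-\frac{2\eps}3
\ \ge\ e^{-\beta}-\eps.\qedhere
\]
\end{proof}

\subsection{Encoding the Hypergraph by Vectors}\label{sec:embed}

Given a set $C$ of vertices, call $v\in C$ \emph{single} if $C$ contains no other
vertex of the class of $v$.

\begin{lemma}\label{lem:embed}
Let $H$ be a $(k,m)$-partite hypergraph of maximum degree at most $f$, with
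$k\ge2$, and let $d_0=2f^2k(k-1)$. In polynomial time we can give its vertices
weights in $[0,1]^{d_0}$ such that:
\begin{enumerate}
\item every hyperedge is a cover,
\item every cover contains a vertex of each class, and
\item the single vertices of every cover form a clique.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta=1/(2m^2)$. Consider an ordered pair $(U,U')$ of distinct classes. A
vertex has at most $f$ neighbors in any class. So we can greedily color $U$ with
$f^2$ colors such that vertices of the same color have no common neighbor in $U'$.
For each color, let $u_1,\dots,u_p$ be its vertices, and create two dimensions
with the following weights:
\[
\begin{array}{l|cc}
 & \text{first dimension} & \text{second dimension}\\ \hline
u_j & 1-\eta j & 1-\eta(m+1-j)\\
\text{other vertices of }U & 1 & 1\\
\text{neighbors of }u_j\text{ in }U' & \eta j & \eta(m+1-j)\\
\text{all remaining vertices} & 0 & 0
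\end{array}
\]
Doing this for all pairs and colors gives $d_0$ dimensions.

A hyperedge contains a vertex of $U$ and an adjacent vertex of $U'$, and together
they cover both dimensions. This proves the first property. In each of the two
dimensions, the vertices outside $U$ have total weight at most $\eta m^2<1$. This
proves the second.

For the third, let $u\in U$ and $v\in U'$ be single in a cover. Consider the two
dimensions for the color of $u$, and write $u=u_j$. Only $u$ and $v$ contribute to
them. Since $u$ has weight less than $1$, the vertex $v$ must be a neighbor of
some $u_{j'}$. The first dimension gives $j'\ge j$, and the second gives
$j'\le j$. Hence $v$ is adjacent to $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Apply Lemma~\ref{lem:embed} to the hypergraph of Lemma~\ref{lem:hyper}. For
$d>d_0$, repeat a coordinate. In the Yes case, $\OPT\ge m$.

In the No case, suppose that there are $\beta m$ disjoint covers. Each contains a
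vertex of the first class, so $\beta\le1$. Let $Z_C$ be the set of single vertices
of a cover $C$. Since $C$ meets every class, $|C|\ge2k-|Z_C|$. The sets $Z_C$ are
disjoint cliques. Those of size at most $\eps k$ have total size at most
$\eps km$. The others lie inside at most $\beta m$ hyperedges, so their total size
is at most $(1-e^{-\beta}+\eps)km$. Counting items gives
\[
km\ \ge\ \sum_C|C|\ \ge\ 2k\beta m-(1-e^{-\beta}+2\eps)km ,
\]
that is, $2\beta+e^{-\beta}\le2+2\eps$. The left side equals $2$ at $\beta^*$ and
has derivative at least $1$ for $\beta\ge0$. Hence $\beta\le\beta^*+2\eps$.
Replacing $\eps$ by $\eps/2$ proves the theorem.
\end{proof}

\paragraph{AI Declaration}
The results, proofs, and text of this paper were produced by an AI system.

\end{document}
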